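# Global functions and line bundles on Hilbert schemes of projective space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Hilbert schemes of complex projective space which have non-constant global functions, a Picard group that is not finitely generated, and an automorphism group of larger dimension than the projective linear group.

## Introduction

Let $\mathbf H=\mathrm{Hilb}^Q(\mathbb P^n_{\mathbb C})$ be Grothendieck's Hilbert scheme, with its natural scheme structure. It is projective and connected. We show that nevertheless $H^0(\mathbf H,\mathcal O)$ need not be $\mathbb C$, and that $H^1(\mathbf H,\mathcal O)$ need not vanish.

**Theorem 0.1.** *For every sufficiently large $n$ there are a polynomial $Q_0$ and an integer $k_0>0$ with the following property. If $\mathbf H=\mathrm{Hilb}^{Q_0+k}(\mathbb P^n)$ and $k$ runs through the multiples of $k_0$, then*
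$$\dim H^0(\mathbf H,\mathcal O_{\mathbf H})\to\infty\quad\text{and}\quad \dim H^1(\mathbf H,\mathcal O_{\mathbf H})\to\infty .$$

**Corollary 0.1.** *For large $k$ as above, the kernel of $\mathrm{Pic}(\mathbf H)\to\mathrm{Pic}(\mathbf H_{\rm red})$ contains a non-zero complex vector space. In particular $\mathrm{Pic}(\mathbf H)$ is not finitely generated.*

**Corollary 0.2.** *For large $k$ as above, $\dim\mathrm{Aut}(\mathbf H)>\dim PGL(n+1)$.*

## Chapter 1. Earlier results and outline

### 1.1. The state of the question

Hartshorne [Ha] proved that $\mathbf H$ is connected, and Horrocks [Ho] that it is algebraically simply connected. Both theorems concern $\mathbf H_{\rm red}$ only. They determine neither $H^0(\mathcal O_{\mathbf H})$ nor the Lie algebra $H^1(\mathcal O_{\mathbf H})$ of the Picard scheme.

If $\mathbf H$ is smooth, it has a cell decomposition, and these spaces are $\mathbb C$ and $0$. For points in the plane the Picard group was computed by Fogarty [F]. For space curves of degree $d\ge3$ and genus at most $(d-2)^2/4$, Gotzmann [G] described the ample cone and obtained partial results on $\mathrm{Aut}(\mathbf H)$.

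Nilpotent functions on open subsets of Hilbert schemes are known from [Mu], [V] and [J]. These results are local. They give no control over the closure of the support, which always contains a Borel-fixed point. To our knowledge, no example with $h^0(\mathcal O_{\mathbf H})>1$ or $h^1(\mathcal O_{\mathbf H})>0$ was known.

### 1.2. Results which will be used

1. A strongly stable ideal generated in degrees $\le c$ has its first syzygies in degrees $\le c+1$ [EK].
2. For a flat family $\mathcal X\subset\mathbb P^n\times H$, the functor $\mathcal G\mapsto\mathrm{Hom}(\mathcal I_{\mathcal X},\mathcal O_{\mathcal X}(-1)\otimes\mathcal G)$ has the form $\mathrm{Hom}(\mathcal N,\mathcal G)$. The coherent sheaf $\mathcal N$ on $H$ commutes with base change ([EGA], 7.7.8–7.7.9).
3. A quotient sheaf $\mathcal F/\mathcal F'$ has deformations in $\mathrm{Hom}(\mathcal F',\mathcal F/\mathcal F')$ and obstructions in $\mathrm{Ext}^1(\mathcal F',\mathcal F/\mathcal F')$. This also holds relative to a flat deformation of $\mathcal F$ ([HL], 2.2).
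4. On a flag variety, an irreducible homogeneous bundle with dominant weight is globally generated and has no higher cohomology. Its sections form the irreducible representation with that weight [B].

### 1.3. Outline

Chapter 2 defines a Borel-fixed ideal $I$ in eight variables. Let $X$ be a cone over it with a large vertex. Chapters 3 and 4 show that the Hilbert scheme of $X$ has a non-zero ideal sheaf $\mathcal D$ which is killed by the ideal of the closed orbit of $X$. The proof reduces to Borel eigenvectors among tangent vectors; for an earlier study of these see [Sh].

Chapter 5 constructs socle elements with suitable weights in the symmetric algebra of $I$. Here binomial relations are treated as reversible rewriting rules, as in [MM]. In Chapter 6 we add $k$ embedded points to $X$ and take norms of these socle elements. This twists $\mathcal D$ by a bundle which grows with $k$, and in Chapter 7 the twist produces the cohomology classes.

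## Chapter 2. A Borel-fixed ideal in eight variables

### 2.1. Notations

Let $S=\mathbb C[x_1,\dots,x_8]$. For a Laurent monomial $m$, let $m_l$ be the exponent of $x_l$, and put $P_l(m)=m_1+\dots+m_l$. Write $m=m_{\le i}\,m_{>i}$ for the factorization into the first $i$ and the remaining variables. Put
$$t_l=x_l/x_{l+1}\ \ (l\le7),\qquad t_8=x_8,\qquad p=t_4t_5,\qquad q=t_2/p .$$
Multiplication by $t_l$ raises $P_l$ by one and leaves the other partial sums unchanged.

Write $m\ge m'$ if $P_l(m)\ge P_l(m')$ for all $l$. If both monomials lie in $S$, one can then pass from $m'$ to $m$ inside $S$ by multiplying with the $t_l$. A monomial ideal is Borel-fixed exactly when it is closed upwards in this order.

### 2.2. A chain of monomials

A *link* is a pair $(B,A)$, where

- $B=q^ct_3^{c'}$ with $c\ge1$ and $0\le c'\le c$, or $B=qt_1$ and $c=1$;
- $A=t_4^{a_4}t_5^{a_5}t_6^{a_6}t_7^{a_7}$ with $a_4\ge a_5\ge a_6\ge a_7\ge0$.

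It leads from a monomial $\gamma$ to $\gamma B/A$ in $c$ *steps*. Each step multiplies by one of $q,\,qt_3,\,qt_1$, and the last step also divides by $A$. The link $(q,p)$ is called a *hinge*.

Fix six links $(B^{(j)},A^{(j)})$ with $c'>0$ and $a_6>a_7$, such that the quotients $B^{(j)}/A^{(j)}$ are multiplicatively independent. This is possible because the conditions on the exponents define a six-dimensional cone. Let $R\ge7$ and $e$ be large integers, to be chosen in Chapter 5. Put
$$C_j=\big((B^{(j)})^{Re},(A^{(j)})^{Re}\big),\quad L_1=(qt_1,p^{7e}),\quad L_3=(q^2t_3^2,p^e),$$
$$L_-=(q^{2e},p^e),\quad L_+=(q^e,p^{2e}),$$
$$L_4=(q^{2e},t_4^{2e}),\quad L_6=(q^{2e},(pt_6)^6),\quad L_7=(q^{2e},(pt_6t_7)^3).$$
In the sequence
$$L_1,\ C_6,\dots,C_2,\ L_3,\ C_1,\ L_-,\ L_+,\ L_4,\ L_6,\ L_7,\ C_1,\dots,C_6$$
insert a hinge at the beginning, at the end, and between any two neighbours other than $L_-,L_+$.

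Starting from $g_0=x_2^3x_3^{c_0}x_4^{c_0}x_5^3x_6^3x_8^2$, the steps produce monomials $g_0,\dots,g_r$ of the same degree, which we call $s+1$. Write $g_{k+1}=g_kB_k/A_k$ with $B_k\in\{q,qt_3,qt_1\}$. The end points of the links are called *nodes*. Let $f$ be the node between $L_-$ and $L_+$. Every other node is an end point of exactly one hinge.

Only the exponents of $x_3$ and $x_4$ can decrease along the chain, and these never increase. Choose $c_0$ so large that they stay $\ge3$ and that $P_3(g_0)>P_2(g_r)$. The construction gives:

- **(C1)** In each step $P_2$ rises by $1$, and $P_3$ by $0$ or $1$. One has $P_1(g_k)=0$ for $k\le1$ and $P_1(g_k)=1$ for $k\ge2$.
- **(C2)** In each step $P_4,\dots,P_7$ drop by amounts $\delta_4\ge\delta_5\ge\delta_6\ge\delta_7\ge0$, with $\delta_5\ge1$.
- **(C3)** On $g_0,\dots,g_3$ the value of $P_3$ is constant and $P_6=P_7=s-1$. In these three steps $\delta_4=\delta_5$ equals $2,\ 7e+1,\ 2$.
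- **(C4)** $f$ and $g_r$ are divisible by all variables and have $P_6\le s-3$.

### 2.3. The ideal

For $k=2,3$ put $\alpha_k=x_4g_k/x_8^2$. This is a monomial of degree $s$ in $x_1,\dots,x_6$.

**Definition.** $I$ is the smallest Borel-fixed ideal containing all $g_k$ and $\alpha_2,\alpha_3$. The ideal $K$ is the smallest one containing $\alpha_2,\alpha_3$.

The monomial $f$ is minimal in $I$ for the order $\ge$.

Let $\mathcal J$ be the set of Laurent monomials $u$ such that, for some $k$, one has $P_l(u)\ge P_l(g_k)$ for all $l\le7$. Define $\mathcal K$ in the same way with the $\alpha_k$ and $l\le6$. Call $u$ *outside* if $u\notin\mathcal J$, or if $\deg u\le s$ and $u\notin\mathcal K$. This property passes to smaller monomials. A monomial of $S$ is outside exactly when it is not in $I$. Moreover
$$m\in K\ \Longrightarrow\ m/x_a\in\mathcal J\quad\text{for all }a\ge4.\tag{2.1}$$

For $b\in\{1,2,3\}$ and $a\in\{4,\dots,7\}$ put
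$$\kappa_b=\max\{k:P_b(g_k)\le P_b(u)\},\qquad\lambda_a=\min\{k:P_a(g_k)\le P_a(u)\},$$
with the values $-1$ and $r+1$ if the sets are empty. Then $u\notin\mathcal J$ if and only if $\kappa_b<\lambda_a$ for some pair $(b,a)$. Such a pair is a *witness* for $u$. By (C2),
$$P_b(u)<P_b(g_k)\ \text{ and }\ P_4(u)\le P_4(g_k)\ \Longrightarrow\ (b,4)\text{ is a witness.}\tag{2.2}$$

## Chapter 3. First order deformations of $I$

Let $T=\mathrm{Hom}_S(I,S/I)$. Let $\mathrm{Der}\subset T$ be spanned by the $\partial/\partial x_i$ and the $x_j\,\partial/\partial x_i$ with $j>i$. Each of these is non-zero on $g_0$ if $i=2,3$, and on $g_r$ otherwise.

Let $\mathfrak z$ be the set of $v\in T_{\le0}$ such that every $D\in T_{-1}$ lifts to the first order deformation of $I$ defined by $v$. It is a module under the Borel group and contains $\mathrm{Der}$. The aim of this chapter is the equality $\mathfrak z=\mathrm{Der}$.

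### 3.1. Degrees below $-1$

**Lemma 3.1.** $T_{\le-2}=0$.

*Proof.* The monomials in $\mathcal J\cap S$ span a Borel-fixed ideal $J$ of height $\ge2$, generated in degrees $\le s-1$. One has $I_{\ge s+1}=J_{\ge s+1}$.

Let $v$ have degree $\le-2$. The syzygies of $J_{\ge s+1}$ are linear and $I_{\le s}\subset K$. So $v$ lifts to a homomorphism $J_{\ge s+1}\to S/K$. This extends to $J$, because $S/K$ has depth $\ge2$. The syzygies of $J$ are mapped into degrees $\le s-2$, where $K$ is zero. We thus obtain a homomorphism $J\to S$ of negative degree, which must vanish. Hence $v$ is zero on $I_{s+1}$, and then also on $I_s$. ∎

### 3.2. The lifting condition

Choose $\mathbb C$-linear liftings $v,D:I\to S$. The deformed ideal consists of the elements $m+\varepsilon v(m)$ modulo $\varepsilon I$. The rule $m+\varepsilon v(m)\mapsto D(m)+\varepsilon h(m)$ defines a homomorphism if and only if
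$$xh(m)-h(xm)\equiv D\big(xv(m)-v(xm)\big)+v\big(xD(m)-D(xm)\big)\pmod I\tag{3.1}$$
for all $m\in I$ and all variables $x$.

From now on $v\in\mathfrak z$ is a torus weight vector. Thus $v(m)=\chi(m)\,md$ for a Laurent monomial $d$ of degree $0$ or $-1$. We put $\chi(m)=0$ unless $m\in I$ and $md\in S\setminus I$. Then $\chi(m)=\chi(xm)$ whenever $m\in I$ and $xmd\notin I$.

For $D(m)=\chi'(m)\,md'$ we may take $h(m)=\theta(m)\,mdd'$, where $\theta(m)=0$ if $mdd'\notin S$. Whenever $xmdd'\notin I$, condition (3.1) reads
$$\theta(m)-\theta(xm)=\big(\chi(m)-\chi(xm)\big)\chi'(xmd)+\big(\chi'(m)-\chi'(xm)\big)\chi(xmd').\tag{3.2}$$

We use the following maps $D$. Let $\mu$ be a monomial in $x_1,\dots,x_i$, and let $\sigma\in S$ be a monomial of degree $\deg\mu-1$. Define $D=D_i(\mu,\sigma)$ by $D(\mu\rho)=\sigma\rho$ for all monomials $\rho$ in $x_{i+1},\dots,x_8$, and by $D=0$ on the other monomials. This is an element of $T_{-1}$, provided that

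- (i) $\mu\rho\in I$ implies $x_i\sigma\rho\in I$;
- (ii) $\mu\rho/x_j\in I$ for some $j\le i$ implies $\sigma\rho\in I$.

We say that $d$ has *type* $i$ if $d_{\le i}=1/x_i$.

**Lemma 3.2.** *Let $2\le l\le7$, let $m$ and $m'=mt_l$ lie in $I$, and let $u=m'd$ be outside. Then $\chi(m)=\chi(m')$, unless $d$ has type $l+1$, or $d$ has type $l$ and $d_{l+1}=0$.*

*Proof.* Put $w=x_lmd=x_{l+1}u$. If $w\notin I$, both values equal $\chi(x_lm)$. So let $w\in I$. Below we find $D=D_i(w_{\le i},\sigma)\in T_{-1}$ with $i>l$, such that $D(w)$ is not in $I$ and is divisible by neither $x_l$ nor $x_{l+1}$. Then $\theta(m)=\theta(m')=0$. Subtracting the equations (3.2) for $(m,x_l)$ and $(m',x_{l+1})$ gives
$$\chi(m)-\chi(m')=\big(\chi'(m')-\chi'(m)\big)\,\chi(x_{l+1}m'd').\tag{3.3}$$
The right side vanishes unless $d_{\le i}$ is $1/x_l$ or $1/x_{l+1}$. This proves the lemma.

It remains to choose $D$. Write $\mu=w_{\le i}$.

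*1st case: $u$ has a witness $(b,a)$ with $b\le l$.* As $w\in\mathcal J$, we have $a>l$. Take $i=a$ and
$$\sigma=x_1^{P-1}x_{a+1}^{\deg\mu-P},\qquad P=P_a(g_r).\tag{3.4}$$
For $j\le a$, every $\mu\rho/x_j$ has the witness $(b,a)$. So (ii) is empty, and $\mu\rho\notin K$ by (2.1). If $\mu\rho\in I$, it therefore has degree $\ge s+1$, and $x_a\sigma\rho\ge g_r$. This gives (i). Finally $P_a(D(w))<P_a(g_r)$.

*2nd case: $l=2$ and $u$ has a witness $(3,a)$.* Take $i=3$ and $\sigma=x_1^{\deg\mu-1}$. Condition (ii) is clear, and (i) follows from $\deg\mu\ge P_3(g_0)>P_2(g_r)$. The pair $(3,a)$ is a witness for $D(w)$.

*3rd case: $u\in\mathcal J$ and $w\notin K$.* Then $w$ is a minimal generator of degree $s+1$. Take $i=8$. Take $\sigma=x_1^{s-1}x_8$ if $l\le6$, and $\sigma=x_1^Px_6^{s-P}$ with $P=P_5(g_r)$ if $l=7$. Both monomials lie in $J_s\setminus K$, as required.

*4th case: $u\in\mathcal J$ and $w\in K$.* Here $\deg u\le s$ and $u\notin\mathcal K$. The monomials $u,w$ have the same $P_1,P_2$, and $P_3(u)\ge P_3(\alpha_k)$ by (C3). Take $k\in\{2,3\}$ maximal with $P_2(u)\ge P_2(\alpha_k)$. Then $P_a(u)<P_a(\alpha_k)\le P_a(w)$ for some $a\in\{4,5,6\}$, so $a>l$.

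Use (3.4) with $i=a$ and $P=P_a(\alpha_3)$. If $\mu\rho\in K$, then $x_a\sigma\rho\ge\alpha_3$. If $\mu\rho\in I\setminus K$, then $x_a\sigma\rho\ge g_r$. For $j\le a$ no $\mu\rho/x_j$ lies in $\mathcal K$. If it lies in $I$, it has degree $\ge s+1$, and $\sigma\rho\ge g_r$. Finally $D(w)$ has degree $\le s$ and is not in $\mathcal K$. ∎

**Conclusion 3.1.** *Let $\chi(m)\ne0$, $u=md$ and $2\le l\le7$, and suppose $d$ is not of type $l+1$. If $u\,t_l^{\,u_{l+1}+1}$ is outside, then $d_{l+1}\ge0$. This applies whenever $u$ has a witness not containing $l$.*

Indeed, if $d_{l+1}<0$, then $m\,t_l^{\,u_{l+1}+1}$ lies in $I$ and $\chi$ vanishes on it, contrary to Lemma 3.2.

**Conclusion 3.2.** *If $d$ is not of type $\ge4$ and $\alpha_kd\notin\mathcal J$, then $\chi(\alpha_k)=\chi(g_k)$.*

This follows from Lemma 3.2 and $x_8\alpha_k=g_kt_4t_5t_6t_7$.

**Lemma 3.3.** *Suppose $P_i(d)<0$. Let $y\ne y'$ be among $x_1,\dots,x_i$, let $\nu,\sigma$ be monomials of equal degree in these variables, and let $\rho,\rho'$ be monomials in the other variables. Assume:*

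- *$\nu\rho$, $\nu y\rho'$ and $\nu y'\rho'$ lie in $I$;*
- *$D_i(\nu y',\sigma)$ satisfies (i) and (ii); let $d'$ be its weight;*
- *$\nu y\,\mathrm{lcm}(\rho,\rho')$, $\nu y'\,\mathrm{lcm}(\rho,\rho')$ and $\nu yy'\rho'$ become outside on multiplication by $dd'$.*

*Then $\chi(\sigma y\rho')=\chi(\sigma\rho)+c$, where $c$ is independent of $\sigma$, and $c=0$ unless $d_{\le i}=1/y$.*

*Proof.* Equation (3.2) gives $\theta(\nu y\rho)=\theta(\nu\rho)$ and $\theta(\nu y'\rho)=\theta(\nu\rho)+\chi(\sigma\rho)$. Passing through $\mathrm{lcm}(\rho,\rho')$, it also gives $\theta(\nu y\rho')=\theta(\nu y\rho)$ and $\theta(\nu y'\rho')=\theta(\nu y'\rho)$. In all these equations $\chi'(xmd)=0$, because $P_i(d)<0$. The two equations ending at $\nu yy'\rho'$ now yield
$$\chi(\sigma\rho)=\big(\chi(\nu y'\rho')-\chi(\nu y\rho')\big)\chi'(\nu yy'\rho'd)+\chi(\sigma y\rho').\qquad∎$$

### 3.3. Admissible vectors

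Call a weight vector $v\in\mathfrak z$ *admissible* if $[E_{ij},v]\in\mathrm{Der}$ for all $E_{ij}=x_i\,\partial/\partial x_j$ with $i<j$. If $\mathfrak z\ne\mathrm{Der}$, a Borel eigenvector of $\mathfrak z/\mathrm{Der}$ lifts to an admissible $v\notin\mathrm{Der}$. Subtracting a derivation of weight $d$ preserves admissibility.

If $dx_i/x_j$ is not a weight of $\mathrm{Der}$, then $[E_{ij},v]=0$. This means
$$(m_j+d_j)\,\chi(m)=m_j\,\chi(mx_i/x_j)\quad\text{whenever }m\in I,\ mdx_i/x_j\notin I.\tag{3.5}$$

**Lemma 3.4.** *An admissible $v$ which vanishes on all $g_k$, $g_kt_1$ and $\alpha_k$ is zero. If $d$ has type $\ge3$, the $g_kt_1$ may be omitted.*

*Proof.* It suffices to show that $v$ commutes with all $E_{l,l+1}$. For $l=1$ this holds because a derivation vanishing on all $g_k$ is zero. If $d$ has type $\ge3$, it holds because $dt_1$ is not a weight of $\mathrm{Der}$.

Suppose $[E_{l,l+1},v]\ne0$ with $l\ge2$. Then $\chi(gt_l)\ne0=\chi(g)$ for $g=g_0$ or $g=g_r$. Since $dt_l$ is a weight of $\mathrm{Der}$, Lemma 3.2 shows that $d$ has type $l$ and $d_{l+1}=0$. We may thus take $g=g_0$ if $l=2$, and $g=g_r$ otherwise. Then $gt_{l-1}t_ld$ is outside. Applying (3.5) to $E_{l-1,l+1}$ gives $\chi(gt_{l-1}t_l)=0$. Applying it to $E_{l-1,l}$ then gives $\chi(gt_l)=0$, a contradiction. ∎

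**Lemma 3.5.** *Let $v\ne0$ be admissible, with $d$ not of type $\ge4$. Then $d_l\ge0$ for $l\ge4$, and $d_3\ge0$ unless $d$ has type $3$.*

*Proof.* By Lemma 3.4 there is $m\in\{g_k,g_kt_1,\alpha_k\}$ with $\chi(m)\ne0$. Put $u=md$ and $\bar d_l=P_l(d)$. We use Conclusion 3.1 throughout.

*1st case: $m=\alpha_k$ and $u\in\mathcal J$.* We show that this cannot occur.

Suppose $P_b(u)<P_b(\alpha_2)$ for some $b\le2$. Then $d_4,\dots,d_8\ge0$, so $\bar d_4\le0$. Hence $P_4(u)\le P_4(g_2)+1<P_4(g_1)$, which contradicts $u\in\mathcal J$.

Otherwise take $k'\in\{2,3\}$ maximal with $P_2(u)\ge P_2(\alpha_{k'})$, and $a\in\{4,5,6\}$ minimal with $P_a(u)<P_a(\alpha_{k'})$. Then $d_{l+1}\ge0$ for all $l\ge3$ with $l\ne a$. With (C3) this gives
$$0\le\bar d_3\le\dots\le\bar d_a,\qquad \bar d_{a+1}\le0.$$
So $k=3$, $k'=2$, $a\le5$ and $\bar d_a\le1$. Now $u\in\mathcal J$ forces $\bar d_4,\bar d_5\ge1$. Thus $\bar d_4=1$ and $a=4$, whence $\bar d_5\le0$, a contradiction.

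*2nd case: $m\ne\alpha_k$ and $u\in\mathcal J$.* Then $\deg u=s$ and $u\notin\mathcal K$. Conclusion 3.1 with $l=7$ gives $d_8\ge0$, so $P_7(u)\le s-2$. For $l\le6$ the monomial $u\,t_l^{\,u_{l+1}+1}$ therefore has $P_6\le s-1$ and is outside. The assertion follows.

*3rd case: $u\notin\mathcal J$.* By Conclusion 3.2 we may assume $m=g_k$ or $m=g_kt_1$. Comparing the sizes of the steps in (C1) and (C2) gives:

- (a) if $\bar d_3\le\bar d_2<0$, then $\kappa_3\le\kappa_2$;
- (b) if $\bar d_2\le\bar d_3$ and $\bar d_3\ge0$, then $\kappa_2\le\kappa_3$;
- (c) if $a\ge5$, $\bar d_4\le\bar d_a$ and $\bar d_a\ge0$, then $\lambda_4\ge\lambda_a$.

We exclude the negative exponents in turn. If $d_{l+1}<0$ and $d$ is not of type $l+1$, every witness contains $l$. Each time we exhibit a witness which does not.

Suppose $d_3<0$ and $d$ is not of type $3$. A witness has the form $(2,a)$, and $\bar d_3\le\bar d_a$. If $\bar d_a<0$, then $\kappa_3<k<\lambda_a$. If $\bar d_a\ge0$, then $\kappa_2<\lambda_a\le k$, so $\bar d_2<0$ and (a) applies. Either way $(3,a)$ is a witness. From now on, therefore, $\bar d_2\le\bar d_3$ or $d$ has type $3$.

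Suppose $d_4<0$. A witness has the form $(3,a)$. If $\bar d_3\ge0$, then $(2,a)$ is a witness by (b). If $\bar d_3<0$, then $\bar d_2\le0$ and $\bar d_4<0$, so $(2,4)$ is a witness.

Suppose $d_{a+1}<0$ with $4\le a\le7$. A witness has the form $(b,a)$. Moreover $\bar d_3\le\dots\le\bar d_a$ and $\bar d_{a+1}\le0$.

- If $\bar d_a\ge0$ and $a\ge5$, then $(b,4)$ is a witness by (c).
- If $\bar d_a\ge0$ and $a=4$, then $\lambda_5\ge k\ge\lambda_4$, so $(b,5)$ is a witness.
- If $\bar d_a<0$, then $\bar d_{a+1}\le-2$, so $a\le6$. Since $\bar d_2\le0$, the pair $(2,a+1)$ is a witness. ∎

### 3.4. Every admissible vector is a derivation

Let $v\ne0$ be admissible. In each case we subtract a derivation so that Lemma 3.4 applies.

*1st case: $d$ has type $i$ with $4\le i\le7$.* Put $P=P_i(g_r)$. Let $\Phi$ be the set of monomials $m\in I$ with $m_{\le i}=x_1^{P-1}x_i$. For these, $P_i(md)<P$. So $\chi$ is constant on $\Phi$, say equal to $\psi$.

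Suppose $\psi\ne0$. Conclusion 3.1 gives $d_l\ge0$ for $l\ge i+2$. If $d_{i+1}<0$, then $i\le6$, and $x_1^{P-1}x_i(g_r)_{>i}\,d$ has the witness $(2,i+1)$, contrary to Conclusion 3.1. Hence $dx_i\in S$. Subtracting $\psi\,dx_i\,\partial/\partial x_i$, we may assume $\psi=0$.

Now let $m\in I$ satisfy $P_2(m)=P_2(g_k)$ and $P_i(m)=P_i(g_k)$ for some $k$. We claim $\chi(m)=0$. This is clear if $m_i=0$. Otherwise (3.5) gives $\chi(m)-\chi(mt_{i-1})=\chi(m)/m_i$. The monomial $mt_{i-1}d$ has the witness $(2,i)$. By (3.3) and (3.4), the difference is zero or a value of $\chi$ on $\Phi$. This proves the claim. In particular all $\chi(g_k)$ vanish.

If $i=7$, then $\alpha_kd\notin S$. If $i\le6$, apply Lemma 3.3 with
$$y=x_{i-1},\quad y'=x_i,\quad\nu=\sigma=(\alpha_k)_{\le i}/x_i,\quad\rho'=(\alpha_k)_{>i},\quad\rho=x_8^2\rho'.$$
The first two monomials to be tested have the witness $(2,i)$. The third has degree $\le s$ and is not in $\mathcal K$. We get $\chi(\alpha_kt_{i-1})=\chi(g_kx_4/x_i)=0$. Then $\chi(\alpha_k)=0$ by (3.5).

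*2nd case: $d=1/x_8$.* Use (3.5), and (3.3) in the 3rd case of Lemma 3.2 with $l=7$. They give $\chi(g_k)=(g_k)_8\,\chi(x_8\sigma)$, where $\sigma$ is independent of $k$. So $v$ agrees with a multiple of $\partial/\partial x_8$ on all $g_k$. Both vanish on the $\alpha_k$.

In the remaining cases Lemma 3.5 applies. In particular $P_4(d)\le0$.

*3rd case: $d$ has type $3$.* By (2.2) and (3.5), the ratio $\chi(m)/m_3$ has the same value $\psi_k$ at $g_k$, $g_kt_2$ and $g_kt_1t_2$. If $B_k\ne qt_3$, Lemma 3.2 gives $\chi(g_{k+1})=\chi(g_kpB_k)$, so $\psi_{k+1}=\psi_k$.

If $B_k=qt_3$, apply Lemma 3.3 with
$$i=3,\quad y=x_2,\quad y'=x_3,\quad\nu=\sigma=(g_kt_2)_{\le3},\quad\rho=(g_k)_{>3},\quad\rho'=(g_{k+1})_{>3}.$$
Its last hypothesis follows from (2.2), since the exponent of $x_4$ does not increase along the chain. We get $\chi(g_{k+1}t_2)=\chi(g_kt_2)$, so again $\psi_{k+1}=\psi_k$. After subtracting a derivation, $v$ vanishes on all $g_k$. By Conclusion 3.2 it vanishes on the $\alpha_k$.

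If $d$ is not of type $\ge3$, then $d_l\ge0$ for all $l\ge3$. So $P_2(d)\le0$, and two cases are left.

*4th case: $P_2(d)<0$.* Put
$$c_k(j)=\chi\big(x_1^jx_2^{P_2(g_k)-j}(g_k)_{>2}\big),\qquad(g_k)_1\le j\le P_2(g_k).$$
Apply Lemma 3.3 with $i=2$, $\nu=x_1^{P_2(g_k)}$, $\rho=(g_k)_{>2}$, $\rho'=(g_{k+1})_{>2}$, and both choices of $y$. Conditions (i) and (ii) hold for every $\sigma$ if $k=0$, and for every $\sigma$ divisible by $x_1$ if $k\ge1$. The last hypothesis follows from (2.2) as before. For $\min(k,1)\le j\le P_2(g_k)$ we obtain
$$c_{k+1}(j+1)=c_k(j)+\epsilon_1,\qquad c_{k+1}(j)=c_k(j)+\epsilon_2,$$
where $\epsilon_i$ is independent of $j$ and vanishes unless $d_{\le2}=1/x_i$.

So all $c_k$ are affine functions with the same slope $\epsilon_1-\epsilon_2$. As at most one $\epsilon_i$ is non-zero, neither depends on $k$. After subtracting a derivation both are zero, and all $c_k(j)$ are equal. Since $d_1<0$ or $d_2<0$, one of the two extreme values of $c_0$ is zero. Thus $v$ vanishes on all $g_k$ and $g_kt_1$, and by Conclusion 3.2 on the $\alpha_k$.

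*5th case: $P_2(d)=0$.* Then $d=t_1^{-j}$, and $j\in\{1,2\}$ by Lemma 3.4. Passing from $g_k$ through $g_kpB_k$ to $g_{k+1}$, Lemma 3.2 shows that $\chi(g_kt_1^{j-1})$ has the same value $c$ for all $k\ge2$.

If $j=1$, subtract $c\,x_2\,\partial/\partial x_1$ and use Conclusion 3.2. If $j=2$, then $[E_{12},v]$ maps $g_k$ to $-c\,(g_k)_2\,g_k/t_1$ for $k\ge2$. It is a multiple of $x_2\,\partial/\partial x_1$, and $(g_2)_2\ne(g_3)_2$. Hence $c=0$ and $v=0$.

### 3.5. Summary

**Proposition 3.1.** $T_{\le-2}=0$ *and* $\mathfrak z=\mathrm{Der}$. ∎

## Chapter 4. An embedded component along a closed orbit

### 4.1. The cone

Let $N=\dim T_{-1}$ and $n\ge N+9$. Let $S'$ be obtained from $S$ by adjoining $n-7$ variables, among them $u_1,\dots,u_N,u',u''$. Let $X\subset\mathbb P^n$ be defined by $IS'$, and let $L=\{x_1=\dots=x_8=0\}$. Let $Q_0$ be the Hilbert polynomial of $X$, and put $\mathbf H_0=\mathrm{Hilb}^{Q_0}(\mathbb P^n)$.

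The stabilizer $\Pi$ of $X$ in $G=GL(S_1')$ is the stabilizer of the flag $V_i=\langle x_1,\dots,x_i\rangle$, $1\le i\le8$. It is not larger, because the generators of $\mathrm{Der}$ are non-zero. Let $O=G/\Pi\subset\mathbf H_0$ be the reduced orbit, and put
$$\mathcal D=\mathrm{Ann}(\mathcal I_O)\subset\mathcal O_{\mathbf H_0}.$$
This is a homogeneous vector bundle on $O$. The orbit is not open, since $D_8(f,x_1^{s-1}x_8)\notin\mathrm{Der}$. Hence $\mathcal D\subset\mathcal I_O$ and $\mathcal D^2=0$.

### 4.2. A determinant

Let $\mathcal N$ be the sheaf of 1.2(2) on $\mathbf H_0$. Since $S'/IS'$ has depth $\ge2$, homomorphisms of sheaves may be computed with graded modules. By Lemma 3.1, the fibre of $\mathcal N$ at $X$ is dual to $T_{-1}$.

Choose a basis $D_1,\dots,D_N$ of $T_{-1}$, and local generators $e_1,\dots,e_N$ of $\mathcal N$ lifting the dual basis. Each $\partial/\partial u_b$ defines a homomorphism $\mathcal I_{\mathcal X}\to\mathcal O_{\mathcal X}(-1)$, hence a map $\partial_b:\mathcal N\to\mathcal O_{\mathbf H_0}$. Put
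$$\delta=\det\big(\partial_b(e_a)\big)_{1\le a,b\le N}.$$

**Lemma 4.1.** *$\delta$ is a local section of $\mathcal D$.*

*Proof.* Let $\mathfrak f$ be the ideal generated by the coefficients of all relations between the $e_a$. By Cramer's rule $\mathfrak f\delta=0$. Near $X$, the ideal $\mathfrak f$ defines the largest subscheme on which $\mathcal N$ is free of rank $N$. This subscheme contains $O$.

A tangent vector of $\mathbf H_0$ at $X$ has the form $v_0+\sum_uu\,v_u$, where $u$ runs through the new variables, $v_0\in T_0$ and $v_u\in T_{-1}$. If it is tangent to $V(\mathfrak f)$, then every $D\in T_{-1}$ lifts along it. Comparing coefficients of the new variables in (3.1) gives $v_0,v_u\in\mathfrak z$. By Proposition 3.1 the vector is tangent to $O$. As $O$ is smooth, $V(\mathfrak f)=O$ near $X$. ∎

### 4.3. The determinant is not zero

Let $SL_2$ act on $\langle x_1,x_2\rangle$, and let $\Gamma\subset SL_2$ be the stabilizer of $\langle x_1\rangle$.

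In the ordinary tensor product of the exterior algebras on $\vartheta_1,\dots,\vartheta_N$ and on $\zeta_1,\dots,\zeta_N$, the elements $\varphi_{ab}=\vartheta_a\otimes\zeta_b$ commute. They generate a graded Artin algebra $\Lambda_0$, in which $\det(\varphi_{ab})\ne0$. The linear forms $\varphi_a=\sum_b\varphi_{ab}u_b$ satisfy $\varphi_a\varphi_{a'}=0$. Therefore the elements
$$m+\sum_a\varphi_aD_a(m),\qquad m\in I,\tag{4.1}$$
define a pull-back of the universal first order deformation over $T_{-1}$. This family is flat over the polynomial ring in the new variables with coefficients in $\Lambda_0$. It gives a morphism $\mathrm{Spec}\,\Lambda_0\to\mathbf H_0$. The morphism is $\Gamma$-equivariant if the $\vartheta_a$ are identified with the basis dual to the $D_a$.

Let $\mathfrak n$ be the maximal ideal of $\Lambda_0$. Differentiating (4.1) shows $\partial_b(e_a)\equiv\varphi_{ab}$ modulo $\mathfrak n^2$. So $\delta\equiv\det(\varphi_{ab})$ modulo $\mathfrak n^{N+1}$, and $\mathcal D\Lambda_0\ne0$. Put $\Lambda=\Lambda_0/\mathfrak n\mathcal D\Lambda_0$. Nakayama's lemma gives:

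**Conclusion 4.1.** *The ideal $\mathfrak d=\mathcal D\Lambda$ is non-zero and is killed by the maximal ideal of $\Lambda$. The family over $\Lambda$ is constant along $u_1=\dots=u_N=0$.*

## Chapter 5. Socle elements of the symmetric algebra

### 5.1. Relations

The chart of $\mathrm{Proj}\,\mathrm{Sym}(I)$ belonging to $f$ has the coordinate ring
$$\mathcal R=S[\,y_m:m\in I\text{ a monomial}\,]/(y_{x_jm}-x_jy_m,\ y_f-1).$$
The variable $y_m$ has torus weight $m/f$. Let $\mathfrak m$ be generated by all $x_j$ and all $y_m$ with $m\ne f$. As $f$ is minimal, this point is Borel-fixed.

In this chapter $t_l$ ($l\le7$) also denotes $y_{ft_l}$, and $q$ also denotes $y_{fq}$. We keep $t_8=x_8$ and $p=t_4t_5$. Then $x_l=t_lx_{l+1}$ in $\mathcal R$, and
$$x_{l+1}(y_{mt_l}-t_ly_m)=0\qquad(m,\ mt_l\in I).\tag{5.1}$$
Apply this to $ft_2=(fq)p$ and to $g_{k+1}\,pA_k=g_k\,pB_k$. One obtains
$$x_2=x_3pq,\qquad x_3\big(pA_k\,y_{g_{k+1}}-t_2(B_k/q)\,y_{g_k}\big)=0,$$
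where $B_k/q$ stands for $1$, $t_3$ or $t_1$. Multiplying the second equation by $q$ gives $x_2(A_ky_{g_{k+1}}-B_ky_{g_k})=0$. The pair $\alpha_2,\alpha_3$ is treated in the same way.

Hence the following relations hold in $\overline{\mathcal R}=\mathcal R_{\mathfrak m}/\mathrm{Ann}(x_2)$:
$$y_{mt_l}=t_ly_m,\qquad t_2=pq,\qquad qy_{\alpha_2}=py_{\alpha_3},\qquad t_8y_{\alpha_2}=pt_6t_7y_{g_2},$$
$$By_\gamma=Ay_{\gamma'}\quad\text{for every link $(B,A)$ from $\gamma$ to $\gamma'$.}$$
In particular, the maximal ideal of $\overline{\mathcal R}$ is generated by $q$, the $t_l$ with $l\ne2$, the $y_{\alpha_k}$, and the variables of the nodes other than $f$. The links $L_\pm$ give $p^e\in(q^{2e})$ and $q^e\in(p^{2e})$. Since the ring is local,
$$p^e=q^e=0\quad\text{in }\overline{\mathcal R}.\tag{5.2}$$

### 5.2. The excess

We take Laurent monomials modulo $\tau=x_8^2/x_4$, so that $t_8\equiv pt_6t_7$ and $\alpha_k\equiv g_k$.

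For $m\in I$, let $k$ be maximal with $P_b(g_k)\le P_b(m)$ for $b=1,2,3$. Let $\gamma(m)$ be the last node at or before $g_k$. Then $m\ge g_k$ or $m\tau\ge g_k$. Hence the *excess* $\varepsilon(m)\equiv m/\gamma(m)$ is a monomial in $t_1,q,t_3,\dots,t_7$ with non-negative exponents.

We say that the relation $x_jy_m=y_{x_jm}$ *crosses* the links between $\gamma(m)$ and $\gamma(x_jm)$. If it crosses $(B,A)$, then
$$B\mid x_j\varepsilon(m)\quad\text{and}\quad A\mid\varepsilon(x_jm),\tag{5.3}$$
because the $B$'s and the $A$'s involve different variables.

Let $\mathcal R_0$ be the polynomial ring in $t_1,q,t_3,\dots,t_7$ and the node variables, modulo the relations $y_f=1$, $qy_\gamma=py_{\gamma'}$ for each hinge, and $A=B=0$ for each other link. By (5.3), the rule $y_m\mapsto\varepsilon(m)y_{\gamma(m)}$ defines a homomorphism $\mathcal R\to\mathcal R_0$. It maps $\mathfrak m$ into the irrelevant ideal of the graded ring $\mathcal R_0$.

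### 5.3. Construction of the socle elements

Let $\gamma$ be one of the following fourteen monomials:

- $g_0$ or $\alpha_2$;
- the final node of one of the links $L_1,C_6,\dots,C_2$ before $f$;
- the final node of one of the links $C_1,\dots,C_6$ after $f$.

Let $z$ be the product of the variables of the initial nodes of $L_1,L_3$ and of the final nodes of $L_4,L_6,L_7$. Put
$$\eta=q^{e-4}\,p^6\,t_4^e\,t_6^3\;z\;y_{\alpha_2}^3\;y_\gamma^{\,e-16}.$$

**Auxiliary Lemma.** *$\eta\ne0$ in $\overline{\mathcal R}$. It is killed by $t_1,\ q^4,\ t_3^2,\ t_4^e,\ t_5^e,\ t_6^3,\ t_7^3,\ t_8^3$, and by the tenth power of each $y_{\alpha_k}$ and each node variable other than $y_f$.*

*Proof.* The image of $x_2\eta$ in $\mathcal R_0$ is $q^{e-3}t_3p^9t_4^et_6^5t_7^2$ times a product of node variables. Of these, $e-10$ belong to initial nodes of hinges and two to final nodes. Under the hinge relations the exponents of $q$ and $t_5$ therefore stay below $e$, and that of $t_4$ below $2e$. No $A$ or $B$ of another link ever divides the monomial. So the image is non-zero.

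The annihilation statements follow from (5.2). For $q^4$ and $t_5^e$ this is immediate. For $t_1,t_3^2,t_4^e,t_6^3,t_7^3$ use the links $L_1,L_3,L_4,L_6,L_7$ and the factor $z$. For $t_8^3$ use $t_8y_{\alpha_2}=pt_6t_7y_{g_2}$ and $L_7$.

Finally count the pair $\alpha_2,\alpha_3$ as a hinge. Ten further variables at initial nodes of hinges allow $q^{e-6}$ to be exchanged for $p^{e-6}$. Four further variables at final nodes allow $p^4$ to be exchanged for $q^4$. ∎

Multiply $\eta$ by generators of the maximal ideal as long as the product remains non-zero, and then multiply by $x_2$. This gives a monomial $\xi_\gamma$ with
$$\xi_\gamma\ne0,\qquad\mathfrak m\,\xi_\gamma=0\qquad\text{in }\mathcal R_{\mathfrak m}.$$
By (5.1) we have $E_{l,l+1}\xi_\gamma\in\mathbb C\,t_l\xi_\gamma=0$. So $\xi_\gamma$ is a Borel eigenvector. Its weight $w_\gamma$ satisfies $P_8(w_\gamma)\le1+2-3=0$. For fixed $R$ and $e\to\infty$,
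$$P_l(w_\gamma)=e\,P_l(\gamma/f)+\begin{cases}O(1),&l=1,8,\\O(e),&2\le l\le7.\end{cases}\tag{5.4}$$

### 5.4. The weights

Put
$$w^{(0)}=x_1^{-8}x_2^{-7}x_3^{-6}\cdots x_8^{-1},\qquad w^{(1)}=x_1^{-7}x_2^{-8}x_3^{-6}\cdots x_8^{-1}.$$

**Lemma 5.1.** *For suitable $R$ and all large $e$, a positive power of each of $w^{(0)},w^{(1)}$ is a product of weights $w_\gamma$.*

*Proof.* Use the coordinates $(P_1/e;\ P_2/e^2,\dots,P_7/e^2;\ P_8/e)$. Let $\omega_j\in\mathbb R^6$ be the vector $(P_2,\dots,P_7)$ of $\prod_{i\le j}B^{(i)}/A^{(i)}$. The $\omega_j$ form a basis. By (5.4), the fourteen weights converge for $e\to\infty$ to
$$(-1;*;0),\qquad(0;*;-1),\qquad(0;\ \pm R\omega_j+c_j^\pm;\ 0)\quad(1\le j\le6),$$
where the $c_j^\pm$ do not depend on $R$. For large $R$ these limits span the cone $\mathbb R_{\le0}\times\mathbb R^6\times\mathbb R_{\le0}$.

The $e$-th powers of $w^{(0)}$ and $w^{(1)}$ converge to the interior points $(-8;0;-36)$ and $(-7;0;-36)$. For large $e$ they therefore lie in the rational cone spanned by the $w_\gamma$. ∎

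### 5.5. A quotient on which $E_{12}$ acts trivially

Let $\mathfrak e\subset\mathcal R$ be generated by $x_1$ and the $y_{mt_1}$ with $m,mt_1\in I$. Then $E_{12}\mathcal R\subset\mathfrak e$.

**Lemma 5.2.** *For large $e$, no $\xi_\gamma$ lies in $\mathfrak e\mathcal R_{\mathfrak m}$.*

*Proof.* Consider the class of all monomials in the $x_j$ and $y_m$ which arise from $\xi_\gamma$ by applying the defining relations of $\mathcal R$. Their degrees are bounded, since $\xi_\gamma\ne0$ in $\mathcal R_{\mathfrak m}$. The indicator function of the class is thus a linear form on $\mathcal R_{\mathfrak m}$. It suffices to show that no member of the class contains a generator of $\mathfrak e$.

The excess of a member is the product of its factors $x_j$ and of the $\varepsilon(m)$ of its factors $y_m$. A member containing a generator of $\mathfrak e$ has excess divisible by $t_1$ or by $p^{7e}$.

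Call the hinges, $L_3$ and $L_+$ *short*. Suppose a member is reached by crossing short links only. Its excess is that of $\xi_\gamma$ multiplied by
$$(p/q)^{c}\,(p^e/q^2t_3^2)^{c'}\,(p^{2e}/q^e)^{c''},$$
where $c,c',c''$ are the net numbers of forward crossings. All but $O(1)$ of the factors $y_m$ of $\xi_\gamma$ have their node at the beginning of a maximal string of short links. So $c,c',c''\ge-O(1)$.

In the excess of $\xi_\gamma$ the exponents of $t_1,t_3,q,t_5$ are at most $0,\ 2,\ e,\ e+11$. For large $e$ it follows in turn that $c'\le1$, $c''\le1$ and $c\le e+O(1)$. Hence the excess of the member has no factor $t_1$, has $t_3$-exponent $O(1)$, and has $t_5$-exponent less than $7e$.

By (5.3), the next relation applied cannot cross $L_1$ or any $C_j$. Suppose that it is $x_jy_m=y_{x_jm}$ and crosses one of $L_-,L_4,L_6,L_7$. Then $j\le3$. If $j=3$, the first step passed contains $t_3$, so one of the links $C_1,\dots,C_6$ is crossed as well, which is excluded. If $j\le2$, then $x_2$ divides $x_j$, and $q^{2e-1}$ divides $y_m$ in $\overline{\mathcal R}$. By (5.2) this gives $\xi_\gamma=0$, a contradiction.

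So only short links are ever crossed, and the bounds hold on the whole class. ∎

**Conclusion 5.1.** *There is an Artin quotient $\mathcal A$ of $\mathcal R_{\mathfrak m}$ in which all $\xi_\gamma$ are non-zero, and on which $\Gamma$ acts through its torus.*

One takes $\mathcal A=\mathcal R/(\mathfrak e+\mathfrak m^c)$ with $c$ large. From now on $R$, $e$ and $I$ are fixed.

## Chapter 6. Adding embedded points

### 6.1. Norms

Let $Y=\mathrm{Proj}\,\mathrm{Sym}(\mathcal I_X)$. There is a surjection $\mathcal I_X\to\mathcal O_L(-s-1)$ which sends $f$ to $1$ and the other minimal generators to $0$. It defines a $\Pi$-stable copy $\widetilde L\subset Y$ of $L$.

Let $\xi$ be one of the $\xi_\gamma$, and let $h\in S'$ be a form of degree $-P_8(w_\gamma)\ge0$. Then $\xi h$ is a function near $\widetilde L$ which is killed by the ideal of $\widetilde L$. It extends by zero to $Y$, and it depends only on the restriction of $h$ to $L$.

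The locally cyclic quotients form an open subscheme of $\mathrm{Quot}^k(\mathcal I_X)$. It is also the open subscheme of $\mathrm{Hilb}^k(Y)$ consisting of those $W$ which embed into $\mathbb P^n$. It contains the projective scheme $Z_X=\mathrm{Hilb}^k(\widetilde L)$.

Choose $\xi_1,\dots,\xi_k$ among the $\xi_\gamma$, and forms $h_j$ of the corresponding degrees $c_j$. On this open subscheme define
$$\mathrm{Nm}(h_1,\dots,h_k)=\text{coefficient of }z_1\cdots z_k\text{ in }\det\Big(\sum_jz_j\xi_jh_j\ \Big|\ \mathcal O_W\Big).$$
If a function $y$ vanishes on $\widetilde L$, then $y\,\xi_jh_j=0$. Multiplying by the adjugate matrix shows that $\mathrm{Nm}\cdot y=0$ on the universal $W$. Hence $\mathrm{Nm}$ vanishes in a neighbourhood of every point $W\not\subset\widetilde L$. It is supported on $Z_X$ and extends by zero.

Let $w$ be the product of the weights of the $\xi_j$. We have constructed a $\Pi$-equivariant map
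$$M=\mathbb C_w\otimes\bigotimes_j\mathrm{Sym}^{c_j}(S_1'/S_1)\longrightarrow H^0\big(\mathrm{Quot}^k(\mathcal I_X),\mathcal O\big).\tag{6.1}$$
Let $\mathcal M$ be the homogeneous bundle on $O$ with fibre $M$.

### 6.2. Passage to the Hilbert scheme

Let $\pi:\mathbf F\to\mathbf H_0$ be the relative Quot scheme of length $k$ quotients of the universal ideal. It parametrizes pairs of subschemes $X_1\subset X_2$, and $X_2$ defines a morphism
$$\mathbf F\to\mathbf H=\mathrm{Hilb}^{Q_0+k}(\mathbb P^n).$$
Put $Z=G\cdot Z_X$, a closed subset of $\mathbf F$.

The sheaf $\mathcal O_X$ has depth $\ge2$ at all closed points. So $\mathrm{Hom}(\mathcal G,\mathcal O_X)=\mathrm{Ext}^1(\mathcal G,\mathcal O_X)=0$ for every sheaf $\mathcal G$ of finite length. By 1.2(3), the morphism $\mathbf F\to\mathbf H$ is étale along $Z$. It is injective on $Z$, since $X_1$ is obtained from $X_2$ by removing the zero-dimensional components. It therefore identifies the formal neighbourhood of $Z$ with that of its image. Functions supported on $Z$ may thus be regarded as functions on $\mathbf H$.

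Since $\mathcal I_O$ kills $\mathcal D$, a section of $\mathcal D$ can be multiplied by a function on $\pi^{-1}(O)$, and the product is a function on $\mathbf F$. Together with (6.1) this gives $G$-equivariant maps
$$\beta^i:H^i(O,\mathcal D\otimes\mathcal M)\longrightarrow H^i(\mathbf H,\mathcal O_{\mathbf H}).$$
They factor through the cohomology of the nilradical, because $\mathcal D^2=0$.

### 6.3. A test family

For $1\le j\le k$ take the point of $L$ with $u'=1$, $u''=j$ and all other coordinates zero. Map $\mathrm{Spec}\,\mathcal A$ to $\mathbb P^n$ at this point by means of the elements $x_i\in\mathcal A$. Along this map $u_1=\dots=u_N=0$. By Conclusion 4.1, the rule $m\mapsto y_m$ therefore defines a quotient of length one of the ideal (4.1) over $\Lambda\otimes\mathcal A$.

The sum of these $k$ quotients gives a $\Gamma$-equivariant morphism
$$\Sigma=\mathrm{Spec}(\Lambda\otimes\mathcal A^{\otimes k})\to\mathbf F.$$
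If each $h_j$ is a power of $u'$, then $\mathrm{Nm}$ pulls back to the symmetrization of $\xi_1\otimes\dots\otimes\xi_k$ in $\mathcal A^{\otimes k}$. This is non-zero by Conclusion 5.1.

**Conclusion 6.1.** *Pull-back to $\Sigma$ maps the fibre $\mathcal D_X\otimes M$ onto $\mathfrak d\otimes M'$, where $0\ne M'\subset\mathcal A^{\otimes k}$. The group $\Gamma$ acts on $M'$ through the character $w$, and $M'$ is a direct summand of the $\Gamma$-module $\mathcal A^{\otimes k}$.*

## Chapter 7. Proof of Theorem 0.1 and its corollaries

By Lemma 5.1 there are two finite families of elements $\xi_\gamma$ whose total weights are positive powers of $w^{(0)}$ and of $w^{(1)}$. After repeating them, we may assume that both have the same number $k_0$ of members. For a multiple $k$ of $k_0$ we repeat them $k/k_0$ times.

The line bundle on $O$ with fibre $\mathbb C_w$ is $\bigotimes_i(\det V_i)^{w_i-w_{i+1}}$, where $w_9=0$. It is ample if $w_1<\dots<w_8<0$. The bundle with fibre $S_1'/S_1$ is globally generated, and $\mathcal D$ does not depend on $k$.

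### 7.1. Global functions

Use the family belonging to $w^{(0)}$. For large $k$, all irreducible composition factors of $\mathcal D\otimes\mathcal M$ have dominant weights, and these weights tend to infinity with $k$. By 1.2(4), the bundle is globally generated, and the dimensions of all irreducible summands of its space of sections tend to infinity.

By Conclusion 6.1 the map $\mathcal D\otimes\mathcal M\to\pi_*\mathcal O_{\mathbf F}$ is not zero. So $\beta^0\ne0$, and its image contains one of these summands. Hence $h^0(\mathcal O_{\mathbf H})\to\infty$.

### 7.2. The first cohomology group

Use the family belonging to $w^{(1)}$. Let $\varpi:O\to O'$ be the $\mathbb P^1$-bundle which forgets $V_1$. Its fibre through $X$ is $C=SL_2/\Gamma$. On $C$ the line bundle with fibre $\mathbb C_w$ is $\mathcal O(-c)$, where $c=w_1-w_2$ tends to infinity with $k$.

For large $k$ we thus have $\varpi_*(\mathcal D\otimes\mathcal M)=0$. Passing to $R^1\varpi_*$ interchanges the first two entries of each weight, up to a shift by one. So the composition factors of $R^1\varpi_*(\mathcal D\otimes\mathcal M)$ have dominant weights tending to infinity. This bundle is therefore globally generated, and the restriction
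$$H^1(O,\mathcal D\otimes\mathcal M)\to H^1(C,\mathcal D\otimes\mathcal M)\tag{7.1}$$
is surjective. As in 7.1, it now suffices to show $\beta^1\ne0$.

We pull back to $SL_2\times^\Gamma\Sigma$. This scheme is finite over $C$, with structure sheaf the bundle associated with $\Lambda\otimes\mathcal A^{\otimes k}$. Denote associated bundles by a tilde. By Conclusions 4.1 and 6.1, the pull-back of $\beta^1$ is (7.1) followed by
$$H^1(C,\mathcal D\otimes\mathcal M)\to H^1\big(C,\widetilde{\mathfrak d}(-c)\big)\otimes M'\to H^1\big(C,\widetilde\Lambda(-c)\big)\otimes M'\subset H^1\big(SL_2\times^\Gamma\Sigma,\mathcal O\big).$$
The first arrow is surjective, because $C$ is a curve. Its target is non-zero for large $c$. The second arrow is injective for large $c$, because then $H^0\big(C,(\widetilde\Lambda/\widetilde{\mathfrak d})(-c)\big)=0$. The final inclusion holds because $M'$ is a direct summand.

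Thus $\beta^1\ne0$, and $h^1(\mathcal O_{\mathbf H})\to\infty$. Theorem 0.1 is proved. ∎

### 7.3. The corollaries

Let $\mathit{Nil}$ be the nilradical of $\mathcal O_{\mathbf H}$. By 7.2, $H^1(\mathit{Nil})\ne0$. The exponential gives an exact sequence
$$0\to\mathit{Nil}\to\mathcal O_{\mathbf H}^*\to\mathcal O_{\mathbf H_{\rm red}}^*\to1.$$
The global units on $\mathbf H_{\rm red}$ are constant, so they lift. Hence $H^1(\mathit{Nil})$ is the kernel of $\mathrm{Pic}(\mathbf H)\to\mathrm{Pic}(\mathbf H_{\rm red})$. This proves Corollary 0.1.

Let $\varphi\ne0$ lie in the image of $\beta^0$. Its support lies in $Z$, which maps equivariantly onto $O$. So some vector field $\Xi\in\mathfrak{pgl}(n+1)$ is non-zero at a point of this support. Then $\varphi\,\Xi$ is a non-zero derivation of $\mathcal O_{\mathbf H}$ with values in $\mathit{Nil}$. No non-zero element of $\mathfrak{pgl}(n+1)$ has this property, since that algebra acts faithfully on $O$. The Lie algebra of $\mathrm{Aut}(\mathbf H)$ is thus strictly larger than $\mathfrak{pgl}(n+1)$. As $\mathrm{Aut}(\mathbf H)$ is smooth in characteristic zero, Corollary 0.2 follows. ∎

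**Concluding remark.** The dimension $n$ in these examples is very large, and all the classes constructed come from the nilradical. The argument leaves open what happens for Hilbert schemes of points, for curves in $\mathbb P^3$, and for $H^1(\mathbf H_{\rm red},\mathcal O)$.
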